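\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tw}{\mathbb{A}}
\newcommand{\Car}{\mathcal{N}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\Fin}{\operatorname{Fin}}
\newcommand{\covol}{\operatorname{covol}}

\title{Cactus groups are superrigid for measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for $n \geq 6$, every countable group measure equivalent to the cactus group $J_n$ is virtually isomorphic to $J_n$. Moreover, every free mixing action of $J_n$ can be recovered from its orbit equivalence relation, and even from its von Neumann algebra. The proof is cubical. We show that a measurable coupling remembers which hyperplanes split as products and how they cross. The resulting pattern has uncountably many symmetries, which we describe by coordinates resembling Fenchel--Nielsen twists.
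\end{abstract}

\tableofcontents

\section{Introduction}

Let $n \geq 2$. The \emph{cactus group} $J_n$ has one generator $s_{p,q}$ for each pair $1 \leq p<q \leq n$, and its defining relations say that:
\begin{itemize}
\item each $s_{p,q}$ is an involution;
\item $s_{p,q}$ and $s_{m,r}$ commute if the intervals $[p,q]$ and $[m,r]$ are disjoint;
\item $s_{p,q}$ conjugates $s_{m,r}$ to $s_{p+q-r,p+q-m}$ if $[m,r] \subset [p,q]$.
\end{itemize}
Sending $s_{p,q}$ to the permutation that reverses $[p,q]$ defines a morphism $\Sigma : J_n \to S_n$. Its kernel, the \emph{pure cactus group} $PJ_n$, is the fundamental group of the real moduli space $\overline{M}_{0,n+1}(\mathbb{R})$ \cite{DJS,HK}.

Genevois \cite{Gen} developed the median geometry of these groups. He showed that they are virtually cocompact special, pairwise not quasi-isometric, and acylindrically hyperbolic for $n \geq 4$. Their finite and free abelian subgroups have since been studied in \cite{Kim,KK}. Cactus groups thus lie between right-angled Artin groups, whose cubical geometry they share, and mapping class groups of punctured spheres, whose combinatorics they share. In measured group theory, the first family is flexible and the second is as rigid as possible. We determine on which side cactus groups fall.

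\paragraph{Measure equivalence.} A \emph{coupling} of two countable groups is a standard $\sigma$-finite measure space on which they act by commuting measure-preserving actions, each free and with a fundamental domain of finite positive measure. Groups that admit a coupling are \emph{measure equivalent}. This is the case of two lattices in the same locally compact group. It is also the case of \emph{virtually isomorphic} groups, i.e.\ groups that become isomorphic after passing to finite-index subgroups and dividing by finite normal subgroups.

\begin{thm}\label{thm:ME}
Let $n \geq 6$. Every countable group measure equivalent to $J_n$ is virtually isomorphic to $J_n$.
\end{thm}

No finiteness assumption is made on the group, and no integrability or ergodicity assumption on the coupling. The statement fails for $J_3$ and $J_4$, which are measure equivalent to $\Z^2$ and to a free group respectively. We do not settle it for $J_5$. Nevertheless:

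\begin{cor}\label{cor:Class}
For $n,m \geq 2$, the groups $J_n$ and $J_m$ are measure equivalent if and only if $n=m$.
\end{cor}

Superrigidity in the sense of Theorem~\ref{thm:ME} was first proved by Kida for mapping class groups \cite{Kid10}, following Furman's work on higher rank lattices \cite{FurME}. Later examples include certain amalgams of lattices \cite{Kid11}, $\mathrm{Out}(F_N)$ \cite{GH}, Higman groups \cite{HHHig}, and graph products of suitable rigid groups \cite{EH}. In the cubical setting, the closest earlier work is that of Horbez and Huang on right-angled Artin groups, and there the conclusion is the opposite: such a group is measure equivalent to a continuum of groups \cite{HHRaag}. Rigidity for these groups was recovered under additional assumptions of integrability \cite{HHInt} or ergodicity \cite{HHI}. Theorem~\ref{thm:ME} holds although $J_n$ is a-T-menable, virtually embeds into a right-angled Artin group, and virtually splits over subgroups with infinite centre.

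\paragraph{Orbit equivalence and von Neumann algebras.} Rigidity also holds for actions on probability spaces. Recall that orbit equivalent free actions have isomorphic crossed product von Neumann algebras.

\begin{thm}\label{thm:W}
Let $n \geq 6$, and let $J_n \curvearrowright Y$ and $\Lambda \curvearrowright Y'$ be free ergodic probability measure preserving actions of countable groups. Assume that the actions are orbit equivalent, or merely that
$$L^\infty(Y) \rtimes J_n \simeq L^\infty(Y') \rtimes \Lambda.$$
Then $\Lambda$ is virtually isomorphic to $J_n$. If moreover every infinite-order element of $J_n$ acts ergodically on $Y$, for instance if the action is mixing, then $\Lambda \simeq J_n$ and the two actions are conjugate.
\end{thm}

\paragraph{Twists.} The group $J_n$ has finite index in a group $G$ acting on a median graph $X$. Some hyperplanes of $X$, which we call \emph{cuffs}, have a line as a direct factor. One can cut $X$ along a cuff and glue it back after moving one side along this line. Doing so along all the cuffs at once produces a Polish group $\Tw \supset G$, and $G \backslash \Tw$ is a product of infinite dihedral groups, one for each cuff. Both theorems rest on the following statement, in which $\Gamma$ is an explicit finite-index subgroup of $PJ_n$.

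\begin{thm}\label{thm:Taut}
Let $n \geq 6$. Every coupling of $\Gamma$ with itself admits an equivariant measurable map to $\Tw$, where $\Gamma \times \Gamma$ acts on $\Tw$ by left and right multiplication.
\end{thm}

The overall scheme is that of Furman and Kida. In Section~\ref{section:Couplings}, we show that a coupling remembers the crossing graph of the hyperplanes that split as products. This uses Adams' argument on amenable actions \cite{Ada}, and is inspired by the parabolic supports of \cite{HHRaag}. In Section~\ref{section:Twists}, we show that the automorphisms of this graph act through $\Tw$. There, we recognise the vertices of $X$ as finite configurations of cuffs, in the spirit of the heptagons of \cite{Bow} and of the cycles of \cite{HHHig}.

For mapping class groups or Higman groups, the analogous automorphism group is essentially the group itself, and superrigidity follows. Here $\Tw$ is uncountable, and such twisting is a known source of flexibility for amalgams \cite{Kid11}. In Section~\ref{section:Rigidity}, we remove the twists by means of an invariant probability measure on $G \backslash \Tw$.

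\section{Median geometry}

In this section, we set up the median graph $X$ and describe its hyperplanes. We use the vocabulary of \cite[Section~2.1]{Gen} and write $\Car(H)$ for the carrier of a hyperplane $H$. The following properties of median graphs are standard \cite{Sag,Rol}.
\begin{itemize}
\item Two paths with the same endpoints differ by backtracks and flips of squares. A path without backtracks in which no two consecutive edges span a square is a geodesic.
\item Halfspaces and carriers are convex. Finitely many pairwise intersecting convex subgraphs have a common vertex (the \emph{Helly property}).
\item A shortest path between two convex subgraphs crosses exactly the hyperplanes that separate them.
\item The hyperplanes crossing $\Car(H)$ are $H$ and those transverse to $H$. Two distinct hyperplanes whose carriers meet are either transverse or tangent, and not both.
\end{itemize}

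\subsection{Splits and circular orders}

From now on, fix $n \geq 6$ and set $N:=n+1$ and $E:=\{0,1,\ldots,n\}$. A \emph{split} is a partition $\{B,B^c\}$ of $E$ into two \emph{sides}, each with at least two elements. We often name a split by one of its sides. Two splits \emph{overlap} if each side of one meets each side of the other. Given a set $\mathcal{S}$ of splits, its \emph{atoms} are the maximal subsets of $E$ that no member of $\mathcal{S}$ cuts.

\begin{lemma}\label{lem:Atoms}
Let $\mathcal{S}$ be a non-empty set of splits that is connected under overlapping. A split that overlaps no member of $\mathcal{S}$ has a side contained in an atom of $\mathcal{S}$.
\end{lemma}

\begin{proof}
Let $\{C,C^c\}$ be such a split. Each $S \in \mathcal{S}$ has a side contained in $C$ or in $C^c$. If $S$ has a side in $C^c$, then a split overlapping $S$ has no side in $C$. So, up to exchanging $C$ and $C^c$, all the members of $\mathcal{S}$ have a side in $C^c$, and none of them cuts $C$.
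\end{proof}

The Cayley graph of $J_n$ is median, and it is the product of a median graph $X$ with an edge corresponding to $s_{1,n}$ \cite[Theorem~2.7 and Section~7]{Gen}. The group $J_n$ acts on $X$, whose vertices are the cosets $g\langle s_{1,n}\rangle$. To such a vertex we attach the \emph{circular order} $(0,\Sigma(g)(1),\ldots,\Sigma(g)(n))$ on $E$, always considered up to rotation and reversal. An \emph{arc} is a set of consecutive elements. The labelling of edges by sets of strands from \cite[Lemmas~4.3 and~4.4]{Gen} then takes the following form.
\begin{itemize}
\item Edges are labelled by splits. The labels of the edges at a vertex are the splits of its circular order into two arcs, each occurring once. Crossing an edge reverses either of the two arcs.
\item All the edges of a hyperplane have the same label. Two distinct edges at a vertex span a square if and only if their labels do not overlap.
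\end{itemize}
So transverse hyperplanes have distinct non-overlapping labels, and tangent hyperplanes have overlapping labels. Sliding an edge along a path gives:

\begin{fact}\label{fact:Slide}
Let $H$ be a hyperplane labelled $S$, and $C$ a connected subgraph meeting $\Car(H)$. Then $C \subset \Car(H)$ if and only if no label of $C$ overlaps $S$. In this case, no hyperplane labelled $S$ other than $H$ crosses $C$.
\end{fact}

Collapsing all the edges not labelled $S$ gives a projection $\pi_S : X \to T_S$ onto a tree, whose edges are the hyperplanes labelled $S$. We have $d(v,w)=\sum_S d(\pi_S v,\pi_S w)$. When a graph is used as a set, we mean its set of vertices.

Let $G$ be the group of automorphisms $g$ of $X$ that transform all labels by some permutation $\Sigma(g)$ of $E$. This is the familiar $S_{n+1}$-symmetry of $\overline{M}_{0,n+1}(\mathbb{R})$; compare \cite{DJS}.

\begin{fact}\label{fact:Sym}
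If a permutation $\sigma$ carries the circular order at $v$ to the circular order at $w$, then there is a unique $g \in G$ with $gv=w$ and $\Sigma(g)=\sigma$.
\end{fact}

Indeed, a path is determined by its origin and its labels, and backtracks and flips can be read on the labels. So we can send the path from $v$ labelled $S_1,\ldots,S_k$ to the path from $w$ labelled $\sigma S_1,\ldots,\sigma S_k$.

Thus $G$ acts vertex-transitively, with stabilisers of order $2N$. Comparing vertex-stabilisers, we see that $J_n=\{g \in G \mid \Sigma(g)(0)=0\}$ and $PJ_n=\ker \Sigma$. The group $PJ_n$ is torsion-free \cite[Corollary~4.5]{Gen}.

\begin{definition}
We denote by $\Gamma$ the subgroup of $PJ_n$ that preserves both colour classes of the bipartition of every tree $T_S$.
\end{definition}

This is a normal subgroup of finite index in $G$, which acts freely on $X$ and inverts no hyperplane. It also acts freely on $\prod_S T_S$, since the stabiliser of a point has bounded orbits in $X$ and so is finite. We write $\Gamma_H$ for the stabiliser of a hyperplane $H$ in $\Gamma$.

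\subsection{Thick hyperplanes}

A hyperplane or an edge is \emph{thin} if its label has a side of size two, and \emph{thick} otherwise. A \emph{cuff} is a hyperplane whose label has a side of size three, called its \emph{triple}. Since $N \geq 7$, a cuff is thick and has only one triple.

Let $H$ be a thick hyperplane labelled $\{B,B^c\}$, and let $v \in \Car(H)$. Let $X_B(v)$ be the subgraph reached from $v$ by paths all of whose labels have a side properly contained in $B$. Comparing labelled paths shows that it is a copy of the graph $X$ of the cactus group $J_{|B|}$. Its thin edges already suffice to reorder $B$ arbitrarily. By Fact~\ref{fact:Slide},
$$\Car(H)=X_B(v) \times X_{B^c}(v) \times [0,1].$$
In particular, hyperplanes crossing different factors are transverse.

Let $G_B$ be the group of the $g \in G$ such that $\Sigma(g)$ is supported in $B$ and $gv \in X_B(v)$. Such an element preserves the product decomposition. It fixes a vertex and all the labels of the last two factors, so it acts trivially on them. Hence $G_B$ does not depend on $v \in \Car(H)$. It acts transitively on $X_B(v)$ by Fact~\ref{fact:Sym}, and freely because a symmetry of an $N$-gon fixing three vertices is trivial. Since $J_3$ is infinite and $J_m$ contains a non-abelian free group for $m \geq 4$, we obtain:

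\begin{fact}\label{fact:Factors}
The groups $G_B$ and $G_{B^c}$ commute and intersect trivially. The group $\Gamma_B:=\Gamma \cap G_B$ is an infinite normal subgroup of $\Gamma_H$, and it is non-amenable if $|B| \geq 4$. It stabilises every hyperplane crossing $X_{B^c}(v)$.
\end{fact}

Suppose that $H$ is a cuff with triple $B$. Then $X_B(v)$ is a geodesic line, labelled periodically by the three pairs in $B$. We call it a \emph{line} of $H$, and we write $R_H:=G_B$. This is an infinite dihedral group, generated by the reflections of the line in the midpoints of its edges, and $\Sigma$ maps these reflections onto the transpositions of $B$. Let $Z_H \simeq \Z$ be its subgroup of translations. A generator $t$ of $Z_H$ translates by two edges and $\Sigma(t)$ is a $3$-cycle. So $t^3$ is pure and moves $v$ across each of the three labels twice, whence
\begin{equation}\label{eq:Cube}
t^3 \in \Gamma.
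\end{equation}
If $H'$ is a cuff transverse to $H$, its triple lies in $B^c$ and $R_{H'} \leq G_{B^c}$. So $R_H$ and $R_{H'}$ commute, intersect trivially, and both preserve the two halfspaces of $H$.

\begin{lemma}\label{lem:FiniteOrbit}
If $H$ is thick, then $H$ is the only hyperplane with a finite $\Gamma_H$-orbit.
\end{lemma}

\begin{proof}
Suppose that $K \neq H$ has a finite orbit. The finitely many hyperplanes separating $\Car(H)$ from $\Car(K)$ also have finite orbits, so we may assume that the two carriers meet. Then the label of $K$ differs from the label $\{B,B^c\}$ of $H$, so it separates two points $x,y$ of the same side, say $B$. It therefore overlaps $S:=\{x,y\}$, and $\pi_S(\Car(K))$ is a vertex of $T_S$ with a finite $\Gamma_H$-orbit.

Now take a third point $z \in B$ and a vertex of $\Car(H)$ at which $\{x,y,z\}$ is an arc. If $H'$ is the corresponding cuff, then $Z_{H'} \cap \Gamma$ lies in $\Gamma_H$. It translates a geodesic on which every third edge is labelled $S$, so its orbits in $T_S$ are unbounded. This is a contradiction.
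\end{proof}

Our next lemma says that every non-trivial product lies along a thick hyperplane.

\begin{lemma}\label{lem:Product}
Let $C \subset X$ be a connected subgraph whose set of labels is $\mathcal{S} \sqcup \mathcal{U}$. Assume that no member of $\mathcal{S}$ overlaps a member of $\mathcal{U}$, and that each of $\mathcal{S},\mathcal{U}$ contains two overlapping splits. Then $C$ lies in the carrier of a thick hyperplane.
\end{lemma}

\begin{proof}
Let $\mathcal{S}_0$ be a component of $\mathcal{S}$ under overlapping, with at least two members. It has at least four atoms. By Lemma~\ref{lem:Atoms}, every other label of $C$ has a side in an atom of $\mathcal{S}_0$. For two overlapping members of $\mathcal{U}$, these sides are distinct and intersect, so they lie in one atom $B$ with $|B| \geq 3$. We also have $|B^c| \geq 3$.

Every label of $C$ has a side in $B$ or in $B^c$. So the partition of $B^c$ into maximal arcs is the same at all the vertices of $C$. For $S \in \mathcal{S}_0$, let $S^-$ be the side disjoint from $B$. It is an arc at some vertex of $C$, so it lies in one block of this partition. The sets $S^-$ of overlapping splits intersect, and together they cover $B^c$ because $B$ is an atom. Hence there is only one block. Thus $\{B,B^c\}$ labels an edge at each vertex of $C$, and we conclude by Fact~\ref{fact:Slide}.
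\end{proof}

\section{Hyperplanes seen from a coupling}\label{section:Couplings}

In this section, $(\Omega,m)$ is a coupling of two copies $\Gamma_1,\Gamma_2$ of $\Gamma$, and $Y$ is a fundamental domain for $\Gamma_2$. Statements about $\omega \in \Omega$ are meant almost everywhere. Our goal is to attach to $\omega$ a permutation of the thick hyperplanes that preserves transversality.

\subsection{Fields}

Let $A \leq \Gamma_1$. An \emph{$A$-field} is an $A$-invariant and $\Gamma_2$-equivariant measurable map from $\Omega$ to a Borel $\Gamma_2$-space. Given a countable $\Gamma_2$-set $Z$, a \emph{finite $A$-field} in $Z$ is an $A$-field whose values are finite, possibly empty, subsets of $Z$. By $\sigma$-finiteness, there is a sequence of finite $A$-fields whose union contains every other one almost everywhere. We denote this union by $\Fin_A(Z,\omega)$. It plays the role of the set of points of $Z$ with a finite $A$-orbit. It decreases when $A$ grows, and
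\begin{equation}\label{eq:Equiv}
\Fin_A(Z,(\gamma_1,\gamma_2)\omega)=\gamma_2 \Fin_{\gamma_1^{-1}A\gamma_1}(Z,\omega).
\end{equation}
Exchanging $\Gamma_1$ and $\Gamma_2$ defines $\Fin^*_{A'}(Z',\omega)$ for $A' \leq \Gamma_2$ and a countable $\Gamma_1$-set $Z'$.

\begin{lemma}\label{lem:Fields}
The following hold.
\begin{itemize}
\item[(a)] Let $f$ be a $\Gamma_2$-equivariant map from $Z_1 \times \cdots \times Z_r$ to the finite subsets of $Z$. If $z_i \in \Fin_A(Z_i,\omega)$ for all $i$, then $f(z_1,\ldots,z_r) \subset \Fin_A(Z,\omega)$.
\item[(b)] If $A$ is infinite, then $\Fin_A(X,\omega)=\emptyset$.
\item[(c)] Let $z \in Z$ have stabiliser $A' \leq \Gamma_2$. If $z \in \Fin_A(Z,\omega)$ and $z' \in \Fin^*_{A'}(Z',\omega)$ on a set of positive measure, then $z'$ has a finite $A$-orbit.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply $f$ to a product of finite fields.

For the other assertions, note that a finite field can be replaced with $\emptyset$ wherever its cardinality exceeds some $k$. So let $\phi$ be a finite $A$-field with $|\phi| \leq k$, and let $z \in Z$ have stabiliser $A'$. The set $\Omega':=\{\omega \mid z \in \phi(\omega)\}$ is $A \times A'$-invariant, and
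$$m(\Omega'/A')=\int_Y |\phi(y) \cap \Gamma_2 z| \, dm(y) \leq k \, m(Y).$$
If $Z=X$, then $A'$ is trivial and $\Omega'$ has finite measure. As $A$ has a fundamental domain, $\Omega'$ is null when $A$ is infinite. This proves (b).

For (c), choose $\phi$, and a finite $A'$-field $\psi$ in $Z'$ with $|\psi| \leq k$, so that $z' \in \psi(\omega)$ on a non-null part of $\Omega'$. The function
$$u \in Z' \mapsto m(\{\omega \in \Omega' \mid u \in \psi(\omega)\}/A')$$
is $A$-invariant, summable, and positive at $z'$. So the orbit of $z'$ is finite.
\end{proof}

When $Z$ is the set of hyperplanes of $X$, we write $\Hyp_A(\omega)$ and $\Hyp^*_{A'}(\omega)$ for these sets.

\subsection{Normalisers}

\begin{prop}\label{prop:Normaliser}
Let $A,L \leq \Gamma_1$, where $A$ is infinite and normalised by $L$.
\begin{itemize}
\item[(i)] If $\Hyp_A(\omega)$ is finite, then $\Hyp_A(\omega) \subset \Hyp_L(\omega)$.
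\item[(ii)] If $\Hyp_A(\omega)$ is infinite, then $\Hyp_L(\omega)$ contains a thick hyperplane that is equal or transverse to every member of $\Hyp_A(\omega)$.
\item[(iii)] If $A$ is amenable and $L$ is not, then $\Hyp_A(\omega)$ is infinite.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{eq:Equiv}, each $\Fin_A(Z,\cdot)$ is $L$-invariant. This proves (i).

For a split $S$, set $F_S:=\Fin_A(T_S,\omega)$. By Lemma~\ref{lem:Fields}(a), this is a possibly empty subtree, whose edges are the members of $\Hyp_A(\omega)$ labelled $S$. Let $\mathcal{S}=\mathcal{S}(\omega)$ be the set of splits $S$ with $F_S=\emptyset$, and let $\mathcal{U}$ be the set of labels of $\Hyp_A(\omega)$. These sets are disjoint. A hyperplane whose label overlaps $S$ determines a vertex of $T_S$, so no member of $\mathcal{U}$ overlaps a member of $\mathcal{S}$. Consider the convex subgraph
$$C=C(\omega):=\bigcap_{S \notin \mathcal{S}} \pi_S^{-1}(F_S).$$

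\begin{claim}\label{claim:Core}
The subgraph $C$ is non-empty, and $\pi_S(C)=F_S$ for every $S \notin \mathcal{S}$.
\end{claim}

By the Helly property, it suffices to show that $\pi_S^{-1}(u)$ meets $\pi_{S'}^{-1}(F_{S'})$ whenever $S,S' \notin \mathcal{S}$ are distinct and $u \in F_S$. Choose $u' \in F_{S'}$ so that $\pi_{S'}^{-1}(u')$ is as close as possible to $\pi_S^{-1}(u)$, and suppose that these two sets are disjoint. The finitely many hyperplanes separating them belong to $\Hyp_A(\omega)$ by Lemma~\ref{lem:Fields}(a). A shortest path from $\pi_S^{-1}(u)$ enters $\pi_{S'}^{-1}(u')$ through one of them, which is labelled $S'$. So the previous vertex of the path projects into $F_{S'}$, contradicting the choice of $u'$. This proves the claim.

A vertex of $X$ is determined by its projections. So if $\mathcal{S}$ were empty, $C$ would lie in $\Fin_A(X,\omega)$, contrary to Lemma~\ref{lem:Fields}(b). For $S \in \mathcal{S}$, the set $\pi_S(C)$ is infinite, since otherwise it would be a value of a finite $A$-field and would lie in $F_S$. With Claim~\ref{claim:Core}, this shows that the set of labels of $C$ is $\mathcal{S} \sqcup \mathcal{U}$, and that every member of $\Hyp_A(\omega)$ crosses $C$.

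Assume that $\Hyp_A(\omega)$ is infinite. Then each of $\mathcal{S},\mathcal{U}$ contains the label of infinitely many hyperplanes crossing $C$. By Fact~\ref{fact:Slide}, each contains two overlapping splits. So Lemma~\ref{lem:Product} shows that the set of thick hyperplanes whose carriers contain $C(\omega)$ is non-empty. This set is finite, as $X$ is locally finite, and it defines an $L$-field. Its members therefore lie in $\Hyp_L(\omega)$, and (ii) follows.

We turn to (iii). Suppose that $A$ is amenable, that $L$ is not, and that $\Hyp_A$ is finite on an $L \times \Gamma_2$-invariant set $\Omega'$ of positive measure. Let $\overline{T}_S$ be the union of the vertices and ends of $T_S$. It is compact and metrisable for the topology generated by halfspaces.

\begin{claim}
For each split $S$, there is an $L$-field $\Xi_S$ on $\Omega'$ whose values are non-empty finite subsets of $\overline{T}_S$.
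\end{claim}

Where $S \notin \mathcal{S}(\omega)$, take $\Xi_S:=F_S$. For the rest, we use Adams' argument. The $\Gamma_2$-equivariant measurable maps $\Omega \to \mathrm{Prob}(\overline{T}_S)$ form a non-empty weak-$*$ compact convex subset of the dual of $L^1(Y,C(\overline{T}_S))$. By amenability, one of them, say $\mu$, is an $A$-field. Enumerate $L=\{l_1,l_2,\ldots\}$ and replace $\mu(\omega)$ with $\sum_i 2^{-i}\mu(l_i\omega)$. This is still an $A$-field, and its measure class is now $L$-invariant.

Push $\mu(\omega)^{\otimes 3}$ forward by the median map and restrict the result to the vertices of $T_S$. If we get a non-zero measure, its atoms of maximal mass lie in $F_S$. So we get zero where $S \in \mathcal{S}(\omega)$. There, $\mu(\omega)$ gives no mass to vertices, and it is carried by at most two ends, because the median of three distinct ends is a vertex. We take for $\Xi_S(\omega)$ its set of atoms. This proves the claim.

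For $u \in T_S$ and $\xi \in \overline{T}_S$, let $p_k(u,\xi)$ be the average of the Dirac masses at the first $k$ vertices of the geodesic from $u$ to $\xi$, where $\xi$ is repeated if it is reached. Then $\|p_k(u,\xi)-p_k(u',\xi)\|_1 \leq 2d(u,u')/k$. Fix a $\Gamma_2$-equivariant measurable map $o : \Omega' \to X$, and set
$$P_k(\omega):=\bigotimes_S \frac{1}{|\Xi_S(\omega)|} \sum_{\xi \in \Xi_S(\omega)} p_k(\pi_S o(\omega),\xi).$$
The map $P_k$ is $\Gamma_2$-equivariant, and $\|P_k(l\omega)-P_k(\omega)\|_1 \to 0$ for every $l \in L$. As $\Gamma_2$ acts freely on $\prod_S T_S$, we can push $P_k(\omega)$ equivariantly to a probability measure on $\Gamma_2$. Let $f_k(\omega)$ be the mass it gives to the identity, and set $f_k:=0$ outside $\Omega'$. Then $\|f_k\|_1=m(Y \cap \Omega')>0$, and by dominated convergence
$$\|f_k \circ l-f_k\|_1 \leq \int_{Y \cap \Omega'} \|P_k(ly)-P_k(y)\|_1 \, dm(y) \longrightarrow 0.$$
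Integrating $f_k$ over the translates of a fundamental domain of $\Gamma_1$, we get almost $L$-invariant probability measures on $\Gamma_1$. So $L$ is amenable, a contradiction.
\end{proof}

\subsection{The crossing graph is preserved}

Let $\mathscr{X}$ be the graph whose vertices are the thick hyperplanes of $X$ and whose edges connect transverse hyperplanes.

\begin{prop}\label{prop:Recognition}
There is a measurable map $\omega \mapsto \Phi_\omega \in \mathrm{Aut}(\mathscr{X})$ that satisfies $\Phi_{(\gamma_1,\gamma_2)\omega}=\gamma_2 \Phi_\omega \gamma_1^{-1}$.
\end{prop}

\begin{proof}
Let $H$ be a thick hyperplane labelled $\{B,B^c\}$. As $N \geq 7$, we may assume that $|B^c| \geq 4$. Apply Proposition~\ref{prop:Normaliser} to an infinite cyclic subgroup of $\Gamma_B$ and to $L=\Gamma_{B^c}$. By (iii) and (ii), $\Hyp_{\Gamma_{B^c}}(\omega)$ contains a thick hyperplane. Apply it again with $A=\Gamma_{B^c}$ and $L=\Gamma_H$. By (i) or (ii), $\Hyp_{\Gamma_H}(\omega)$ contains a thick hyperplane $K$.

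Symmetrically, $\Hyp^*_{\Gamma_K}(\omega)$ contains a thick hyperplane. By Lemmas~\ref{lem:Fields}(c) and~\ref{lem:FiniteOrbit}, $\Hyp^*_{\Gamma_K}(\omega)=\{H\}$. The same lemmas, with the two groups exchanged, now give $\Hyp_{\Gamma_H}(\omega)=\{K\}$. So $\Phi_\omega(H):=K$ defines a permutation of the thick hyperplanes, whose inverse is given by the symmetric construction. Equivariance follows from \eqref{eq:Equiv}.

Let $H'$ be thick and transverse to $H$. By Fact~\ref{fact:Factors}, $H'$ is stabilised by some $A \in \{\Gamma_B,\Gamma_{B^c}\}$, so $\Phi_\omega(H') \in \Hyp_A(\omega)$. Apply Proposition~\ref{prop:Normaliser} with $L=\Gamma_H$. Since $\Phi_\omega(H') \neq \Phi_\omega(H)$, case (i) cannot occur. So (ii) shows that $\Phi_\omega(H')$ is transverse to $\Phi_\omega(H)$. The same argument applies to $\Phi_\omega^{-1}$.
\end{proof}

\section{Wheels and twists}\label{section:Twists}

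In this section, we describe how the automorphisms of $\mathscr{X}$ act on cuffs. No measure theory is involved until the last proof.

\subsection{Wheels}

The \emph{wheel} of a vertex $v$ is the set of the $N$ cuffs whose carriers contain $v$. If we identify $E$ with $\Z/N\Z$ along the circular order at $v$, the wheel consists of cuffs $H_i$ with triples $\{i-1,i,i+1\}$. Writing $|i-j|$ for the cyclic distance, $H_i$ and $H_j$ are transverse if and only if $|i-j| \geq 3$. By Lemma~\ref{lem:Atoms}, every split overlaps one of these triples. So the intersection of the carriers of the $H_i$ is $\{v\}$, and a wheel determines its vertex.

\begin{prop}\label{prop:Wheel}
Every automorphism $\Phi$ of $\mathscr{X}$ permutes the cuffs, and coincides on each wheel with an element of $G$.
\end{prop}

\begin{proof}
Let $H$ be a thick hyperplane labelled $\{B,B^c\}$. Its link in $\mathscr{X}$ is the join of $\mathcal{L}_B$ and $\mathcal{L}_{B^c}$, where $\mathcal{L}_B$ is the set of thick hyperplanes crossing the factor $X_B$ of $\Car(H)$. The labels occurring in $\mathcal{L}_B$ are all the sets $C \subsetneq B$ with $|C| \geq 3$. So $\mathcal{L}_B$ is empty if $|B|=3$.

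Otherwise, $\mathcal{L}_B$ is not a join: each such $C$ overlaps $B \setminus \{x\}$ for $x \in C$, and the sets $B \setminus \{x\}$ pairwise overlap. Moreover, the largest cliques of $\mathcal{L}_B$ have size $|B|-3$. Indeed, an induction on $|B|$, applied to maximal members, shows that a family of pairwise nested or disjoint such sets $C$ has at most $|B|-3$ members; and the initial arcs of $B$ at a vertex achieve this bound.

Consequently, $\Phi$ sends each non-empty $\mathcal{L}_B$ to some $\mathcal{L}_{B'}$ with $|B'|=|B|$. In particular, it permutes the cuffs. Now fix a wheel $(H_i)$, set $K_i:=\Phi(H_i)$, and let $A_i$ be the triple of $K_i$.

\begin{claim}\label{claim:Labels}
There is an identification of $E$ with $\Z/N\Z$ for which $A_i=\{i-1,i,i+1\}$.
\end{claim}

We count as in Katona's circle method \cite{Kat}. The sets $A_i$ and $A_j$ are disjoint if $|i-j| \geq 3$. As $N \geq 7$, the indices $i$ such that $A_i$ contains a given point therefore lie in an arc of size three. Since $\sum_i |A_i|=3N$, they form exactly such an arc. So the sets $E_j:=A_{j-1} \cap A_j \cap A_{j+1}$ partition $E$, and $A_i=E_{i-1} \sqcup E_i \sqcup E_{i+1}$. The cuffs $H_i,H_{i+1}$ lie in a common $\mathcal{L}_B$ with $|B|=4$, hence so do $K_i,K_{i+1}$. Thus $A_i \cup A_{i+1}=A_i \sqcup E_{i+2}$ has at most four elements. Every $E_j$ is then a singleton, which proves the claim.

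\begin{claim}\label{claim:Star}
Fix an index $c$. A hyperplane $D$ that crosses $\Car(K_i)$ for all $i$ with $|i-c| \geq 3$ also crosses $\Car(K_c)$.
\end{claim}

The triples $A_i$ with $|i-c| \geq 3$ are connected under overlapping, and $A_c$ is one of their atoms. By Lemma~\ref{lem:Atoms}, the label of such a hyperplane $D$ does not overlap $A_c$, so $D$ is not tangent to $K_c$. This settles the case where $\Car(D)$ meets $\Car(K_c)$. Otherwise, some hyperplane $D'$ tangent to $K_c$ separates these two carriers. For $|i-c| \geq 3$, the carrier $\Car(K_i)$ meets both of them, so it is crossed by $D'$. We have just seen that such a $D'$ cannot be tangent to $K_c$. This proves the claim.

\begin{claim}\label{claim:Meet}
The carriers $\Car(K_i)$ pairwise intersect.
\end{claim}

Suppose that a hyperplane $D$ separates two of them. Let $I^0$ be the set of indices $i$ such that $D$ crosses $\Car(K_i)$. The other indices form two non-empty sets $I^+,I^-$, according to the halfspace containing $\Car(K_i)$. Let $W$ be the graph on $\Z/N\Z$ in which $i,j$ are adjacent if $|i-j| \geq 3$. No edge of $W$ connects $I^+$ to $I^-$. By Claim~\ref{claim:Star}, each vertex of $I^\pm$ therefore has a neighbour in $I^\pm$.

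After a rotation, we thus have edges $\{0,i\} \subset I^+$ and $\{j,j'\} \subset I^-$, where $j,j'$ are both within distance two of $0$ and of $i$. We can write $-2 \leq j<0<j' \leq 2$ with $j'-j \geq 3$. As $|i| \geq 3$, the index $i$ lies on the arc between $j'$ and $j$ that avoids $0$. This arc then has length $N-(j'-j) \leq 4$. So $N \leq 8$.

\emph{Case $N=8$.} Necessarily $\{0,4\} \subset I^+$ and $\{2,6\} \subset I^-$. Each odd index has a neighbour in both sets, so it lies in $I^0$. The label of $D$ then overlaps none of $A_1,A_3,A_5,A_7$. These are connected under overlapping and their atoms are singletons, which contradicts Lemma~\ref{lem:Atoms}.

\emph{Case $N=7$.} Here $W$ is the cycle $(0,3,6,2,5,1,4)$. As $|I^0| \leq 3$, one of the gaps between $I^+$ and $I^-$ on this cycle is a single vertex. So, after a rotation, $\Car(K_0)$ and $\Car(K_1)$ are disjoint. Now let $D$ be any hyperplane separating them, with $0 \in I^+$ and $1 \in I^-$. Then $4 \in I^0$, hence $3 \in I^+$ and $5 \in I^-$, hence $6 \in I^0$ or $2 \in I^0$.

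Assume that $6 \in I^0$. Lemma~\ref{lem:Atoms}, applied to $A_4$ and $A_6$, shows that the label of $D$ is $\{3,4\}$, $\{6,0\}$ or $\{1,2\}$. In the first case, $D$ and $K_0$ cross different factors of $\Car(K_4)$, so they are transverse. In the second case, $D$ and $K_3$ cross different factors of $\Car(K_6)$. Both are impossible, so the label is $\{1,2\}$. Symmetrically, if $2 \in I^0$, the label is $\{6,0\}$.

So a shortest path from $\Car(K_0)$ to $\Car(K_1)$ only carries the labels $\{1,2\}$ and $\{6,0\}$, which do not overlap. By Fact~\ref{fact:Slide}, a hyperplane crossing this path is tangent to both $K_0$ and $K_1$, so its label overlaps both $A_0$ and $A_1$. But $\{6,0\} \subset A_0$ and $\{1,2\} \subset A_1$. This contradiction proves Claim~\ref{claim:Meet}.

By the Helly property, the $K_i$ form the wheel of some vertex. A circular order is determined by its arcs of size three. So Claim~\ref{claim:Labels} and Fact~\ref{fact:Sym} provide $g \in G$ with $gH_i=K_i$ for all $i$.
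\end{proof}

\subsection{Twist coordinates}

\begin{definition}
The \emph{twist group} $\Tw$ is the group of permutations $\Phi$ of the set of cuffs such that $\Phi$ and $\Phi^{-1}$ coincide on each wheel with an element of $G$.
\end{definition}

This is a closed group of permutations of a countable set, hence a Polish group. An element of $G$ fixing each cuff of a wheel is trivial. So $G \leq \Tw$, and there is a unique $g_\Phi(v) \in G$ that coincides with $\Phi$ on the wheel of $v$. The group $\Tw$ permutes the wheels, hence the vertices of $X$, and
\begin{equation}\label{eq:Chain}
\Phi v=g_\Phi(v)v, \qquad g_{\Phi\Psi}(v)=g_\Phi(\Psi v)\,g_\Psi(v).
\end{equation}

\begin{lemma}\label{lem:Jump}
Let $\Phi \in \Tw$, let $(v,w)$ be an oriented edge of a hyperplane $D$, and set $j:=g_\Phi(v)^{-1}g_\Phi(w)$. If $D$ is not a cuff, then $j=1$. If $D$ is a cuff, then $j \in R_D$, and $j$ only depends on $\Phi$ and on the oriented hyperplane containing $(v,w)$.
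\end{lemma}

\begin{proof}
The element $j$ fixes every cuff common to the wheels of $v$ and $w$. So it preserves the intersection $Q$ of their carriers, which is convex and contains $v,w$. Also, $\Phi w=g_\Phi(v)jw$.

\emph{Case 1: $D$ is thin.} Say that its label is $\{1,2\}$, in the numbering at $v$. The common cuffs are the $H_i$ with $i \neq 0,3$. Their triples are connected under overlapping, and their only atom that is not a singleton is $\{1,2\}$. So $Q=\{v,w\}$ by Lemma~\ref{lem:Atoms}. As $\Phi w \neq \Phi v$, we have $jw=w$. Then $j$ acts on the wheel of $w$ as a dihedral symmetry with $N-2$ fixed points, so $j=1$.

From now on, $D$ is thick, labelled $\{B,B^c\}$ with $|B| \leq |B^c|$. In particular, $|B^c| \geq 4$. By Case~1, $j$ does not change when we push $(v,w)$ across a square whose other sides are thin. Such moves reorder $B$ and $B^c$ arbitrarily. So, for every three-element subset $A$ of $B$ or of $B^c$, the element $j$ fixes a cuff with triple $A$. It follows that $\Sigma(j)$ is supported in $B$, and is trivial if $|B| \geq 4$.

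Apply Lemma~\ref{lem:Atoms} to the arcs of size three at $v$ contained in $B^c$. Each label of $Q$ either has a side in $B$, or is the middle pair of the arc $B^c$. The latter can only occur if $|B^c|=4$.

\emph{Case 2: $|B| \geq 4$.} The same holds with $B$ and $B^c$ exchanged. So the only possible labels of $Q$ are $\{B,B^c\}$ and the two middle pairs. They do not overlap, so $Q$ is finite by Fact~\ref{fact:Slide}. Thus $j$ is an element of finite order in $PJ_n$, and $j=1$.

\emph{Case 3: $|B|=3$.} Since $\Sigma(j)$ is supported in $B$, the arc $B^c$ is ordered in the same way at $w$ and at $jw$, up to reversal. So $jw \in Q$ does not lie across the middle pair, and $jw \in X_B(v) \cup X_B(w)$. If $jw \in X_B(v)$, then $g_\Phi(jw)=g_\Phi(v)$ by Case~1. This gives $\Phi(jw)=\Phi w$, which is absurd as $w \notin X_B(v)$. So $jw \in X_B(w)$, that is, $j \in R_D$.

Finally, push the edge $(v,w)$ of the cuff $D$ across a square whose other sides belong to $D'$. If $D'$ is not a cuff, $j$ is unchanged. If $D'$ is a cuff, the square gives an identity $jk=k'j'$ with $j,j' \in R_D$ and $k,k' \in R_{D'}$. As these two groups generate their direct product, $j'=j$.
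\end{proof}

For an oriented cuff $\vec{H}$, we denote by $\theta_\Phi(\vec{H}) \in R_H$ the element given by the lemma. Then $\theta_\Phi$ belongs to the space
$$\mathcal{T}:=\left\{\theta \mid \theta(\vec{H}) \in R_H \text{ and } \theta(-\vec{H})=\theta(\vec{H})^{-1} \text{ for every oriented cuff } \vec{H}\right\}.$$
Along $\Car(H)$, the map $g_\Psi$ only changes by right multiplication by elements that preserve $\vec{H}$. So $\Psi\vec{H}:=g_\Psi(v)\vec{H}$, for $v \in \Car(H)$, defines an action of $\Tw$ on oriented cuffs. If $(v,w)$ is an edge of $\vec{H}$, then $\Psi w=g_\Psi(v)\theta_\Psi(\vec{H})w$ is joined to $g_\Psi(v)w$ by thin edges. With \eqref{eq:Chain}, this gives
\begin{equation}\label{eq:Action}
\theta_{\Phi\Psi}(\vec{H})=g_\Psi(v)^{-1}\,\theta_\Phi(\Psi\vec{H})\,g_\Psi(w).
\end{equation}

\begin{prop}\label{prop:Coordinates}
The map $\Phi \mapsto \theta_\Phi$ induces a bijection $G \backslash \Tw \to \mathcal{T}$.
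\end{prop}

\begin{proof}
We have $\theta_\Phi=\theta_\Psi$ if and only if $g_\Phi(v)g_\Psi(v)^{-1}$ does not depend on $v$, that is, if and only if $G\Phi=G\Psi$.

Let $\theta \in \mathcal{T}$ and fix a vertex $o$. Define $g : X \to G$ by $g(o)=1$, by $g(w)=g(v)\theta(\vec{H})$ if $(v,w)$ is an edge of an oriented cuff $\vec{H}$, and by $g(w)=g(v)$ along other edges. This is consistent around squares, because $R_H$ and $R_{H'}$ commute for transverse cuffs. For a cuff $K$, set $\Phi(K):=g(v)K$, which does not depend on $v \in \Car(K)$. We have to show that $\Phi \in \Tw$.

The set $\{g(v)v \mid v \in X\}$ is stable under taking neighbours. Indeed, let $w$ be a neighbour of $v$. If $(v,w)$ does not lie in a cuff, then $g(v)w=g(w)w$. If it lies in $\vec{H}$, then $w':=\theta(\vec{H})^{-1}w$ lies on the line of $H$ through $w$, so $g(w')=g(w)$ and $g(v)w=g(w')w'$. Thus every wheel is the image of a wheel under $\Phi$, and it only remains to prove that $\Phi$ is injective.

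Suppose first that $\theta$ is supported on one cuff $H$. Then $\Phi$ acts as an element of $R_H$ on the cuffs whose carriers lie in the halfspace of $H$ not containing $o$, and it fixes the other cuffs. As $R_H$ preserves this halfspace, $\Phi$ is a bijection. By \eqref{eq:Action}, left multiplication by such elements of $\Tw$ modifies one coordinate at a time, in an arbitrary way. So every finitely supported $\theta$ comes from an element of $\Tw$, and the corresponding $\Phi$ is injective. In general, the images of two given cuffs only depend on finitely many coordinates of $\theta$, so $\Phi$ is injective too.
\end{proof}

Thus $\Tw$ acts on $\mathcal{T}$ on the right, by $\theta_\Phi \cdot \Psi=\theta_{\Phi\Psi}$, and the stabiliser of the trivial element $\mathbf{1}$ is $G$. By \eqref{eq:Action}, $(\theta \cdot \Psi)(\vec{H})$ is the image of $\theta(\Psi\vec{H})$ under the bijection
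\begin{equation}\label{eq:Coord}
R_{\Psi H} \to R_H, \qquad r \mapsto g_\Psi(v)^{-1}\,r\,g_\Psi(w)=\left(g_\Psi(v)^{-1}\,r\,g_\Psi(v)\right)\theta_\Psi(\vec{H}).
\end{equation}
We call it a \emph{coordinate map} of $\Psi$.

\begin{proof}[Proof of Theorem~\ref{thm:Taut}]
By Proposition~\ref{prop:Wheel}, restriction to cuffs is a continuous morphism $\mathrm{Aut}(\mathscr{X}) \to \Tw$. Compose it with the map $\omega \mapsto \Phi_\omega^{-1}$ from Proposition~\ref{prop:Recognition}.
\end{proof}

\section{Superrigidity}\label{section:Rigidity}

\subsection{Measure equivalence}

We use Furman's representation theorem in the following form.

\begin{thm}[{\cite[Theorem~3.5]{Kid11}}]\label{thm:Furman}
Let $\Gamma$ be a countable subgroup of a standard Borel group $\Tw$. Assume that every coupling of $\Gamma$ with itself admits an equivariant measurable map to $\Tw$, and that the Dirac mass at the identity is the only probability measure on $\Tw$ invariant under conjugation by $\Gamma$. Then, for every coupling $\Omega$ of $\Gamma$ with a countable group $\Lambda$, there are a morphism $\rho : \Lambda \to \Tw$ and a measurable map $\Theta : \Omega \to \Tw$ such that, almost everywhere,
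$$\Theta((\gamma,\lambda)\omega)=\gamma\,\Theta(\omega)\,\rho(\lambda)^{-1}.$$
\end{thm}

The first assumption is Theorem~\ref{thm:Taut}. For the second, push a conjugation-invariant probability measure forward by $\Phi \mapsto \Phi(H)$, where $H$ is a cuff. The result is $\Gamma_H$-invariant, so its atoms have finite orbits. By Lemma~\ref{lem:FiniteOrbit}, $\Phi(H)=H$ almost surely, as required.

\begin{proof}[Proof of Theorem~\ref{thm:ME}]
Let $\Lambda$ be measure equivalent to $J_n$. Take a coupling $(\Omega,m)$ of $\Gamma$ with $\Lambda$, and maps $\rho,\Theta$ as above. Through $\rho$, the group $\Lambda$ acts on vertices, cuffs and $\mathcal{T}$, and we omit $\rho$ from the notation. We write $\covol$ for the measure of a fundamental domain in $\Omega$.

The map $\omega \mapsto \theta_{\Theta(\omega)}$ is $\Gamma$-invariant. It sends the normalised measure on $\Omega/\Gamma$ to a $\Lambda$-invariant probability measure $\nu$ on $\mathcal{T}$. Let $\nu_{\vec{H}}$ be its marginal on the countable set $R_H$. The coordinate maps of $\lambda \in \Lambda$ send $\nu_{\lambda\vec{H}}$ to $\nu_{\vec{H}}$.

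Given $\theta \in \mathcal{T}$, Proposition~\ref{prop:Coordinates} provides $\Psi \in \Tw$ with $\theta_\Psi=\theta$. To \emph{recentre at $\theta$} means to replace $(\Theta,\rho)$ with $(\Theta\Psi^{-1},\Psi\rho\Psi^{-1})$. This preserves equivariance, moves $\theta$ to $\mathbf{1}$, and moves $\nu$ to $\nu \cdot \Psi^{-1}$. Our goal is to find a point of $\mathcal{T}$ fixed by a finite-index subgroup of $\Lambda$.

\emph{Step 1: stabilisers.} Let $V$ be a set of representatives of the $\Gamma$-orbits of vertices. For $v \in X$, the set $\Omega_v:=\{\omega \mid \Theta(\omega)v \in V\}$ is a fundamental domain for $\Gamma$, and $\lambda\Omega_v=\Omega_{\lambda v}$. So the stabiliser $\Lambda_v$ preserves a set of finite positive measure, and it is finite. In particular, $\ker\rho$ is finite. Each $\omega$ lies in exactly $|V|$ of the sets $\Omega_v$. Integrating over a fundamental domain of $\Lambda$, we get
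\begin{equation}\label{eq:Covol}
\covol(\Gamma)\sum_{v \in \Lambda \backslash X}\frac{1}{|\Lambda_v|}=|V|\covol(\Lambda)<\infty.
\end{equation}
The same holds for every finite-index subgroup of $\Lambda$.

By Lemma~\ref{lem:Jump}, an element of $\Tw$ coincides on each line with an element of $G$, so $\Tw$ permutes the lines. Given a line $\ell$, choose a line $\ell'$ such that $\Omega':=\{\omega \mid \Theta(\omega)\ell=\ell'\}$ is not null. This set is invariant under the stabiliser of $\ell'$ in $\Gamma$, which is infinite, so $m(\Omega')=\infty$. It is disjoint from $\lambda\Omega'$ for $\lambda \notin \Lambda_\ell$, so $m(\Omega') \leq |\Lambda_\ell|\covol(\Lambda)$. Hence $\Lambda_\ell$ is infinite. As vertex-stabilisers are finite, some element of $\Lambda_\ell$ acts on $\ell$ as a non-trivial translation.

\emph{Step 2: reduction to translations.} For $\nu$-almost every $\theta$, each coordinate $\theta(\vec{H})$ is an atom of $\nu_{\vec{H}}$. After recentring at such a point, $1$ is an atom of every $\nu_{\vec{H}}$. We claim that every atom $r$ of $\nu_{\vec{H}}$ then lies in $Z_H$.

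Let $(v,w)$ be an edge of $\vec{H}$, let $\ell$ be the line of $H$ through $v$, and let $\lambda \in \Lambda_\ell$ translate $\ell$ non-trivially. Then $\lambda$ fixes $\vec{H}$, and its coordinate map permutes the finitely many atoms of each given mass. Replacing $\lambda$ with a power, we may assume that this map fixes $1$ and $r$. By \eqref{eq:Coord}, this means that $g_\lambda(v)=g_\lambda(w)$ and that this element commutes with $r$. As it translates $\ell$ non-trivially, $r$ is not a reflection. This proves our claim.

Let $\mathcal{T}^+ \subset \mathcal{T}$ be the set of points all of whose coordinates are translations. By \eqref{eq:Coord}, the set $\Tw^+:=\{\Psi \mid \theta_\Psi \in \mathcal{T}^+\}$ is the stabiliser of $\mathcal{T}^+$, so it is a subgroup. We have shown that $\Theta$ takes its values in $\Tw^+$ almost everywhere. By equivariance, $\rho(\Lambda) \leq \Tw^+$.

From now on, we write the groups $Z_H \simeq \Z$ additively. The coordinate maps of $\Tw^+$ restrict to maps of the form $r \mapsto \pm r+b$. So the action of $\Tw^+$ extends to the space $\frac12\mathcal{T}^+$ of points with coordinates in $\frac12 Z_H$. Let $c(\vec{H}) \in \frac12 Z_H$ be the midpoint of the smallest interval containing the atoms of maximal mass of $\nu_{\vec{H}}$. Then
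\begin{equation}\label{eq:Centre}
c \in \tfrac12\mathcal{T}^+ \text{ is fixed by } \Lambda.
\end{equation}

\emph{Step 3: a finite-index subgroup.} The point $c$ need not lie in $\mathcal{T}$, so we approximate it modulo $3$. Set $\theta_1:=4c \in \mathcal{T}^+$. The coordinates of $\theta_1-c$ lie in $\frac32 Z_H$. By \eqref{eq:Centre}, so do those of $\theta_1 \cdot \lambda-c$, for every $\lambda \in \Lambda$. Hence the coordinates of $\theta_1 \cdot \lambda-\theta_1$ lie in $\frac32 Z_H \cap Z_H=3Z_H$.

Recentre at $\theta_1$. The measure $\nu$ is still carried by $\mathcal{T}^+$, and now $\theta_\lambda(\vec{H}) \in 3Z_H$ for all $\lambda$ and $\vec{H}$. By \eqref{eq:Cube}, $3Z_H \subset \Gamma$. So the class of $g_\lambda(v)$ in the finite group $G/\Gamma$ does not depend on $v$. By \eqref{eq:Chain}, it defines a morphism $\Lambda \to G/\Gamma$. Let $\Lambda_0$ be its kernel.

\emph{Step 4: a fixed point.} Suppose that $\lambda \in \Lambda_0$ stabilises a cuff $H$, and let $v \in \Car(H)$. Then $g_\lambda(v) \in \Gamma_H$, so $\lambda$ preserves both orientations of $H$. Moreover, $g_\lambda(v)$ centralises $Z_H$: it is pure, and a generator $t$ of $Z_H$ satisfies $\Sigma(t) \neq \Sigma(t^{-1})$. So the coordinate map of $\lambda$ on $Z_H$ is a translation. It preserves the probability measure $\nu_{\vec{H}}$, so it is the identity.

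We can therefore choose the coordinate $0$ on one cuff in each $\Lambda_0$-orbit, and extend this choice by the coordinate maps. We get a point of $\mathcal{T}^+$ fixed by $\Lambda_0$. After recentring at this point, $\rho(\Lambda_0) \leq G$.

The vertex-stabilisers of $\Lambda_0$ now have order at most $2N|\ker\rho|$. By \eqref{eq:Covol}, $\Lambda_0$ has finitely many orbits of vertices, so $\rho(\Lambda_0)$ has finite index in $G$. As $\ker\rho$ is finite and $J_n$ has finite index in $G$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Class}]
Suppose that $J_n$ and $J_m$ are measure equivalent. If one of $n,m$ is at least $6$, the two groups are quasi-isometric by Theorem~\ref{thm:ME}, and $n=m$ by \cite[Corollary~7.4]{Gen}. Next, $J_2$ is finite, $J_3$ is infinite amenable, and $J_4,J_5$ are non-amenable. Finally, $J_4$ is virtually a hyperbolic surface group and $J_5$ is virtually the fundamental group of a closed aspherical $3$-manifold \cite[Section~7]{Gen}. The first $\ell^2$-Betti number is positive for the former and, by \cite{LL} and geometrisation, zero for the latter. Its vanishing is an invariant of measure equivalence \cite{Gab}.
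\end{proof}

\subsection{Orbit equivalence and von Neumann algebras}

\begin{lemma}\label{lem:Cartan}
For every free ergodic probability measure preserving action $J_n \curvearrowright Y$, the algebra $L^\infty(Y)$ is the only Cartan subalgebra of $L^\infty(Y) \rtimes J_n$, up to unitary conjugacy.
\end{lemma}

\begin{proof}
By Ioana's theorem \cite[Theorem~1.1]{Ioa}, this holds for every amalgam $J' \ast_C J''$ such that $[J':C] \geq 3$, $[J'':C] \geq 2$, and some finite family of conjugates of $C$ has finite intersection.

The splits $\{0,i\}$ pairwise overlap, so the hyperplanes carrying these labels are dual to a tree, on which $J_n$ acts. The stabiliser in $J_n$ of a vertex of $X$ exchanges the two edges with such labels at this vertex. So $J_n$ is transitive on the oriented edges of the tree. The vertices of the tree have degree at least $n$, since we can reorder $\{1,\ldots,n\}$ arbitrarily without crossing these hyperplanes. This gives an amalgam as above, where $C$ is the stabiliser of an oriented edge.

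For each $i$, choose a hyperplane labelled $\{0,i\}$. Every split $S$ overlaps some $\{0,i\}$. So an element of $\Gamma$ stabilising these $n$ hyperplanes fixes a vertex in every $T_S$, and it is trivial. The corresponding conjugates of $C$ thus have finite intersection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:W}]
By Lemma~\ref{lem:Cartan}, an isomorphism of crossed products can be assumed to send $L^\infty(Y')$ to $L^\infty(Y)$. So the actions are orbit equivalent \cite{Sin}. There is then a coupling $\Omega$ of $J_n$ with $\Lambda$ such that $\Omega/\Lambda \simeq Y$ and $\Omega/J_n \simeq Y'$ equivariantly, and $\covol(J_n)=\covol(\Lambda)$ \cite{FurOE}. The first assertion follows from Theorem~\ref{thm:ME}.

Now assume that the infinite-order elements of $J_n$ act ergodically on $Y$. View $\Omega$ as a coupling of $\Gamma$ with $\Lambda$, and take $\Theta,\rho,c$ as at the end of Step~2 above. For $h \in J_n$, the map $\omega \mapsto h^{-1}\Theta(h\omega)\Theta(\omega)^{-1}$ is $\Lambda$-invariant, and its distribution on $\Omega/\Lambda$ is invariant under conjugation by $\Gamma$. So this map is trivial, and $\Theta$ is $J_n$-equivariant.

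Set $\delta(\omega):=c \cdot \Theta(\omega)^{-1} \in \frac12\mathcal{T}^+$. By \eqref{eq:Centre}, $\delta$ descends to $Y$, and $\delta(hy)=\delta(y) \cdot h^{-1}$ for $h \in J_n$. Fix an oriented cuff $\vec{K}$. The function $y \mapsto \delta(y)(\vec{K})$ is invariant under the infinite cyclic group $Z_K \cap J_n$, so it is constant. Some transposition of the triple of $K$ fixes $0$, so $R_K \cap J_n$ contains a reflection. This reflection changes the sign of our function, which therefore vanishes.

Thus $\theta_{\Theta(\omega)}=c$ almost everywhere, and in particular $c \in \mathcal{T}$. After recentring at $c$, both $\Theta$ and $\rho$ take their values in $G$. By \eqref{eq:Covol}, $\rho(\Lambda)$ has finite index in $G$.

The map $\Theta$ induces a $J_n$-equivariant map from $Y$ to the finite set $G/\rho(\Lambda)$. Some infinite-order element acts trivially on this set, so the map is constant. Up to conjugating $\rho$ in $G$, we may assume that $\Theta$ takes its values in $\rho(\Lambda)$. Then $J_n \leq \rho(\Lambda)$. The fibres of $\Theta$ over $\rho(\Lambda)$ have a common measure $a$, and
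$$a\,[\rho(\Lambda):J_n]=\covol(J_n)=\covol(\Lambda)=a/|\ker\rho|.$$
So $\rho$ is an isomorphism onto $J_n$. The fibre $\Theta^{-1}(1)$ is a fundamental domain for both groups, and it is invariant under all the elements $(\rho(\lambda),\lambda)$. It therefore identifies $Y$ with $Y'$ so as to conjugate the two actions through $\rho$.
\end{proof}

\section{Open problems}

\paragraph{Five strands.} For $n=5$, the thick hyperplanes are pairwise non-transverse flats. Their stabilisers are amenable and the graph $\mathscr{X}$ has no edges, so neither Section~\ref{section:Couplings} nor Section~\ref{section:Twists} applies.

\begin{question}
Is every countable group measure equivalent to $J_5$ virtually isomorphic to $J_5$?
\end{question}

\paragraph{Group von Neumann algebras.} The twists have an operator algebraic analogue, where the translations in $Z_H$ are replaced with the unitaries of $L(Z_H)$.

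\begin{question}
Let $n \geq 6$. Does $L(\Lambda) \simeq L(J_n)$ imply that $\Lambda$ is virtually isomorphic to $J_n$?
\end{question}

\paragraph{Generalisation.} Every Coxeter group has an associated cactus group \cite{DJS}. Section~\ref{section:Couplings} uses little beyond the labelling of hyperplanes and the product structure of their stabilisers, whereas wheels rely on circular orders.

\begin{question}
For which finite Coxeter groups is the generalised cactus group superrigid for measure equivalence?
\end{question}

\end{document}
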